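\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{set}[prop]{Setting}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{ex}[prop]{Example}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pf}{\noindent Proof.\ }
\newcommand{\qd}{\quad$\diamond$\medskip}
\begin{document}

\begin{center}
{\LARGE On Gorenstein rings and complete intersections\\[1mm] with decreasing Hilbert function.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent Let $R$ be a one-dimensional Gorenstein local ring with multiplicity $e$, embedding dimension $v$ and Hilbert function $H_R$. We prove that $H_R$ is non-decreasing if $e\le v+5$, and that this fails for $e=v+6$. More precisely, for each $e-v\geq 6$ and each $h\ge 2$ we find the maximum of $H_R(h-1)-H_R(h)$; it is attained by symmetric numerical semigroups. Further we construct one-dimensional complete intersections with decreasing Hilbert function in every embedding dimension $v\ge4$, which is the optimal range. For $v\ge 6$ they can be chosen to be numerical semigroup rings.
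\end{abstract}

\noindent{\footnotesize {\it Keywords}: Hilbert function, Gorenstein ring, Complete intersection, Numerical semigroup.\\
{\it Mathematics Subject Classification}: Primary 13H10; Secondary 13D40, 14H20.}

\section{Introduction.}

Let $(R,\m,k)$ be a one-dimensional Cohen-Macaulay local ring with multiplicity $e$ and embedding dimension $v$. Its Hilbert function $H_R(h)=\dim_k\m^h/\m^{h+1}$ is eventually equal to $e$, but when the associated graded ring has depth zero it need not reach this value monotonically. For rings containing a field, $H_R$ is non-decreasing if $v\le3$ \cite{El}, while decreasing examples exist for every $v\geq4$ \cite{GR,Or}. Rossi asked in \cite[Problem 4.9]{Ro} whether the Gorenstein property forces $H_R$ to be non-decreasing. The results closest to ours are the following.
\begin{itemize}
\item Oneto and Tamone \cite{OT} proved that the answer is positive for Gorenstein numerical semigroup rings with $e\le v+4$.
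\item Oneto, Strazzanti and Tamone \cite{OST} showed that in general it is negative. They obtained Gorenstein rings with $H_R$ decreasing at any given level $h\geq 2$ outside two arithmetic progressions; one of their examples has $e=64$, $v=53$.
\item For complete intersections, monotonicity is a long-standing conjecture, see \cite{Pu1,Pu2}. It holds in codimension two \cite{Pu1}; see also \cite{ERV}.
\item For numerical semigroup rings, Gorenstein or not, there is a decreasing example with $v=10$ \cite{MT}. The range $4\le v\le 9$ is recorded as open in \cite{DDM}.
\end{itemize}

The aim of this paper is to find exactly for which values of $e-v$, and for which values of $v$, a Gorenstein ring can have decreasing Hilbert function.

In Section 2 we compare the modules $\m^h/x\m^{h-1}$, with $x$ superficial, by means of multiplication by a second element. The key point is an inequality for principal ideals of an Artinian Gorenstein ring, see (\ref{pencil}). It replaces the analysis of Ap\'ery sets made in \cite{OT}, and it needs no assumption on the characteristic or on the existence of a coefficient field.

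In Section 3 we determine the largest possible value of $H_R(h-1)-H_R(h)$ for given $h$ and $e-v\geq6$, see (\ref{bound}) and (\ref{sharp}). It follows that {\it every one-dimensional Gorenstein local ring with $e\le v+5$ has non-decreasing Hilbert function}, and that a decrease at level $h$ is possible exactly when
$$e-v\ge10\ \ (h=2),\qquad e-v\ge 9\ \ (h=3),\qquad e-v\ge6\ \ (h\ge4),$$
see (\ref{levels}). All these cases occur for symmetric semigroups, including the levels not covered in \cite{OST}. Example (\ref{small}) has $e=31$, $v=25$.

In Section 4 we disprove the conjecture on complete intersections: {\it for every $v\ge4$ there is a one-dimensional complete intersection of embedding dimension $v$ with decreasing Hilbert function}, see (\ref{ci}). For $v\ge6$ we obtain numerical semigroup rings of this kind, see (\ref{cisemi}). We do not settle the case of semigroup rings with $v=4,5$.

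\section{Preliminaries.}

We write $\ell$ for length, and we set $\binom ab=0$ when $0\le a<b$. For a set $Y$ of integers, $hY$ is the set of sums of $h$ elements of $Y$.

\begin{set}\label{setting}\rm
$(R,\m,k)$ is a one-dimensional Cohen-Macaulay local ring and $G=\bigoplus_h\m^h/\m^{h+1}$. We assume $k$ infinite: replacing $R$ by $R[X]_{\m R[X]}$ affects neither $H_R$ nor the Gorenstein property.
\begin{enumerate}
\item $\Delta_R(h):=H_R(h-1)-H_R(h)$. We say that $H_R$ {\it decreases at level} $h$ if $\Delta_R(h)>0$. This never happens for $h=1$.
\item $x\in\m\setminus\m^2$ is a superficial element. For $h\geq1$ let $B_h:=\m^h/x\m^{h-1}$ and $b_h:=\ell(B_h)$. Since $\ell(\m^{h-1}/x\m^{h-1})=e$, we have the well-known formulas
$$H_R(h-1)=e-b_h,\qquad \Delta_R(h)=b_{h+1}-b_h,\qquad c:=e-v=b_2 .$$
\item $A:=R/xR$ and $\n:=\m A$. Since $\m^2\cap xR=x\m$, we have $B_2\cong\n^2$ and $\ell(\n^2)=c$.
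\item Let $R=k[[S]]$, where $S$ is a numerical semigroup with least positive element $e$, and let $M=S\setminus\{0\}$. We take $x=t^e$. Then $Y=M-e$ contains $0$, and $b_h=|hY\setminus(h-1)Y|$ for $h\geq2$. The ring $R$ is Gorenstein if and only if $S$ is {\it symmetric}, that is, $a\in S\iff f-a\notin S$ for all $a\in\Z$, where $f$ is the Frobenius number \cite{Ku}.
\end{enumerate}
\end{set}

For $r\in\N$ let $\kappa(r)$ be the least $\kappa\in\N$ with $r\le\binom{\kappa+1}2$. If $r=\binom a2+j$ with $0\le j\le a$, we put
$$r^{[h]}:=\binom{a+h-2}{h}+\binom{j+h-2}{h-1}\qquad(h\ge2).$$
This number does not depend on the choice of $(a,j)$, it is strictly increasing in $r$, and $r^{[2]}=r$. We need the following special cases of three classical theorems.

\begin{prop}\label{classical}
Let $E$ be a standard graded algebra over an infinite field.
\begin{enumerate}
\item {\rm (Macaulay, \cite[Theorem 4.2.10]{BH})} If $\dim E_i\le r^{[i]}$ for some $i\geq2$, then $\dim E_h\le r^{[h]}$ for all $h\ge i$.
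\item {\rm (Green, \cite[Theorem 4.2.12]{BH})} For a general $u\in E_1$ we have $\dim uE_1\ge\kappa(\dim E_2)$.
\item {\rm (Kruskal-Katona, \cite{Kr,Ka})} A simplicial complex with $\binom a2+j$ edges, $0\le j\le a$, has at most $\binom a3+\binom j2$ two-dimensional faces.
\end{enumerate}
\end{prop}

If $A$ is Artinian Gorenstein, then $0:(0:I)=I$ and $\ell(0:I)=\ell(A/I)$ for every ideal $I$. For $y,u\in A$ the kernel of $u$ on $0:y$ is $0:(y,u)$. Hence
\begin{equation}\label{dual}
\ell\big(u(0:y)\big)=\ell\big((y,u)/yA\big),\qquad\text{and}\qquad I(0:y)=0\iff I\subseteq yA .
\end{equation}

\section{Technical analysis of the modules $B_h$.}

Elements $y$ which minimize $\ell(A/yA)$ were studied by Watanabe \cite{Wa}. Part 2 of the next lemma is the analogue, for lengths, of a standard property of a matrix of maximal rank in a pencil. Part 3 is where the Gorenstein property is used.

\begin{lemma}\label{pencil}
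Let $(A,\n,k)$ be an Artinian Gorenstein local ring with $\n\ne0$ and $k$ infinite.
\begin{enumerate}
\item The maximum of $\ell(yA)$, for $y\in\n$, is attained at some $y\notin\n^2$.
\end{enumerate}
Let $y$ attain the maximum, let $u\in\n$ and let $\tau=\ell((y,u)/yA)$. Then
\begin{enumerate}\setcounter{enumi}{1}
\item $u(0:y)\subseteq yA$.
\item $\ell(yA)\ge2\tau$. If $u^2\notin yA$, then $\ell(yA)\ge2\tau+2$.
\end{enumerate}
\end{lemma}
\pf {\it 1, 2.} Let $y$ attain the maximum, let $u\in\n$ and let $C=A[X]/(y+Xu)$. The $A[X]$-module $C$ has a finite filtration whose factors are $k[X]$, say $\rho$ times, or $k[X]/(p)$ with $p$ irreducible. For $\lambda\in A$ we have $C/(X-\lambda)C=A/(y+\lambda u)$, so additivity along the filtration gives
$$\ell\big(A/(y+\lambda u)\big)=\rho+\ell\big(0:_C(X-\lambda)\big).$$
The last term vanishes if the residue of $\lambda$ is not a root of any of the polynomials $p$. Hence $y+\lambda u$ attains the maximum for such $\lambda$. If $y\in\n^2$, taking $u\notin\n^2$ and $\lambda$ a unit proves {\it 1}.

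Moreover, by the choice of $y$ the last term vanishes for $\lambda=0$, so $X$ is regular on $C$. If $a\in 0:y$, then $Xua=(y+Xu)a=0$ in $C$. Thus $ua=0$ in $C$, and setting $X=0$ we get $ua\in yA$.

{\it 3.} Let $I=(y,u)$, $y_0=y$, and $y_i=u+\lambda_iy$ for $i=1,2,3$, where the $\lambda_i$ have distinct residues. Any two of $y_0,\dots,y_3$ generate $I$, and $\ell(I/y_iA)\ge\tau$ by the choice of $y$. For $i\ne j$ we have $I(0:y_j)=y_i(0:y_j)\subseteq y_iA$. Further $I(0:y)\subseteq yA$ by {\it 2}. So we have a chain
$$I(0:y_3)\ \subseteq\ I(0:y_3)+I(0:y)\ \subseteq\ yA\cap y_1A\cap y_2A\ \subseteq\ y_1A\cap y_2A\ \subseteq\ I .$$
By (\ref{dual}) the first ideal has length $\ell(I/y_3A)\ge\tau$. Since $y_1A+y_2A=I$, the last quotient has length $\ell(I/y_1A)+\ell(I/y_2A)\ge2\tau$. Therefore $\ell(yA)+\tau=\ell(I)\ge3\tau$.

Assume $u^2\notin yA$. The first inclusion is strict, because $y_3$ kills $I(0:y_3)$, while $y_3I(0:y)=u^2(0:y)\ne0$ by (\ref{dual}). The third one is strict, because $y_1y_2\equiv u^2$ modulo $yA$. Hence $\ell(I)\ge3\tau+2$.\qd

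The next lemma allows us to apply (\ref{classical}) to lengths. For Macaulay's theorem over Artinian rings see \cite{BN}. We denote by $u^*$ the class of $u\in\m$ in $G_1$.

\begin{lemma}\label{filtr}
With Setting \ref{setting}, let $J$ be an $\m$-primary ideal and $r=\ell(\m^2/J\m)$. There are a standard graded $k$-algebra $E$ and a non-empty Zariski open set $\Omega\subseteq G_1$ such that:
\begin{enumerate}
\item $\dim E_h=\ell(\m^h/J\m^{h-1})$ for all $h\ge1$.
\item If $u^*\in\Omega$, then $\ell((u\m+J\m)/J\m)\ge\kappa(r)$.
\item If $u^2\in J\m$ whenever $u^*\in\Omega$, then $E_1$ has a basis of elements with square zero.
\end{enumerate}
\end{lemma}
\pf Let $R=I_0\supset I_1\supset\dots\supset I_p=J$ be a chain of ideals with simple quotients. Reading $J\m^{-1}$ as $J$, put
$$E^i=\bigoplus_{h\ge0}\frac{I_{i-1}\m^h+J\m^{h-1}}{I_i\m^h+J\m^{h-1}}\qquad(1\le i\le p).$$
This graded module over the Rees algebra of $\m$ is killed by $\m$ and is generated by one element of degree zero. So it can be identified with a graded quotient of $G$. Let $E=k\oplus\bigoplus_iE^i_+$, with $E^i_+E^j_+=0$ for $i\ne j$. The spaces $E_h^i$ are the factors of a filtration of $\m^h/J\m^{h-1}$, and this gives {\it 1}.

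Choose $\Omega$ so that (\ref{classical}.2) holds for $u^*\in\Omega$ in each $E^i$, and put $\kappa_i=\dim u^*E^i_1$. Then
$$r\le\sum_i\binom{\kappa_i+1}2\le\binom{\sum_i\kappa_i+1}2,$$
so $\sum\kappa_i\geq\kappa(r)$. The map $u:\m/J\to\m^2/J\m$ respects the filtrations, hence its image has length at least $\sum\kappa_i$. This proves {\it 2}.

Under the assumption in {\it 3}, the elements of $\Omega$ have square zero in each $E^i$, and their images span $E_1^i$.\qd

\begin{prop}\label{key}
Let $R$ be Gorenstein with $c=e-v\ge1$. Then one of the following holds.
\begin{enumerate}
\item[$(a)$] $\Delta_R(2)\le-1$, and $\Delta_R(h)\le0$ for all $h\ge3$.
\item[$(b)$] There is an integer $r\ge1$ such that $r+2\kappa(r)+3\le c$ and
$$\Delta_R(2)\le r^{[3]}-\kappa(r)-1,\qquad\Delta_R(3)\le r^{[4]}-1,\qquad\Delta_R(h)\le r^{[h+1]}\quad(h\ge4).$$
\end{enumerate}
\end{prop}
\pf Choose $y\in\m$ whose image in $A$ is as in (\ref{pencil}.1). Put $J=(x,y)$, $\bar b_h=\ell(\m^h/J\m^{h-1})$ and $r_0=\bar b_2$. Since $\n^2\cap yA=y\n$, we have
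\begin{equation}\label{count}
\m^2/J\m\cong\n^2/y\n\cong(\n^2+yA)/yA,\qquad c=r_0+\ell(yA)-1 .
\end{equation}

{\it Step 1.} Let $z_h$ be the length of the kernel of $y:B_h\to B_{h+1}$. The cokernel has length $\bar b_{h+1}$. We claim that for $h\ge2$
\begin{equation}\label{kernel}
\Delta_R(h)=\bar b_{h+1}-z_h,\qquad z_h\ge\ell\big(\n^{h-1}(0:_Ay)\big).
\end{equation}
The equality follows from (\ref{setting}.2). If $ya\in xR$, then $a\in\m$ and $ya\in\m^2\cap xR=x\m$. Hence the image of $(xR:y)\m^{h-1}$ in $B_h$ lies in the kernel. This image maps onto $\n^{h-1}(0:_Ay)$, which proves the inequality.

{\it Step 2.} Assume $r_0=0$. Then $\bar b_h=0$ and $\Delta_R(h)\le0$ for all $h\ge2$. If $\n\neq yA$, then $z_2\ge1$ by (\ref{dual}). If $\n=yA$, then $\widehat R$ is a hypersurface with $v=2$ and $e\ge3$, so $H_R(2)=3$. In both cases $(a)$ holds.

{\it Step 3.} Assume $r_0\ge1$ and put $\kappa=\kappa(r_0)$. Let $E$ and $\Omega$ be as in (\ref{filtr}), and let $u^*\in\Omega$. By (\ref{filtr}.2) and (\ref{count}), the ideal $u\n$ has length at least $\kappa\geq 1$ modulo $yA$. So $\tau:=\ell((y,u)A/yA)\ge\kappa+1$. Also $\n^2\not\subseteq yA$. From (\ref{dual}) and (\ref{kernel}) we obtain
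\begin{equation}\label{zz}
z_2\ge\kappa+1,\qquad z_3\ge1 .
\end{equation}
Suppose that $u$ can be chosen with $u^2\notin yA$. Then (\ref{pencil}.3) and (\ref{count}) give $c\ge r_0+2\kappa+3$, and (\ref{classical}.1) gives $\bar b_h\le r_0^{[h]}$. So $(b)$ holds with $r=r_0$.

{\it Step 4.} It remains to consider the case where $u^2\in yA$, that is $u^2\in J\m$, whenever $u^*\in\Omega$. (As $r_0\geq1$, this can happen only if $k$ has characteristic 2.) Now (\ref{pencil}.3) gives $c\ge r_0+2\kappa+1$.

By (\ref{filtr}.3), $E$ is a quotient of a polynomial ring by a homogeneous ideal containing the squares of the variables. For any term order, the standard monomials of $E$ therefore form a simplicial complex, with $r_0$ edges and $\bar b_3$ two-dimensional faces. Write $r_0=\binom\kappa2+j$ with $1\le j\le\kappa$, and put $r=\binom{\kappa-1}2+j-1$. By (\ref{classical}.3),
$$\bar b_3\le\binom\kappa3+\binom j2=r^{[3]},$$
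and so $\bar b_h\le r^{[h]}$ for all $h\ge3$. Since $\kappa(r)\le\kappa-1$, we have $r+2\kappa(r)+3\le c$. By (\ref{kernel}) and (\ref{zz}), $(b)$ holds if $r\ge1$, and $(a)$ holds if $r=0$.\qd

\section{Decrease of the Hilbert function: the role of $e-v$.}

\subsection{The upper bound.}

\begin{set}\label{phi}\rm
Each integer $c\ge6$ can be written uniquely as $c=\binom{s+2}2+q$, with $s\ge2$ and $0\le q\le s+1$. Put $j=\max\{q-2,0\}$ and, for $h\ge2$,
$$\Phi_h(c):=\binom{s+h-1}{h+1}+\binom{j+h-1}{h}-\varepsilon_h,\qquad
\varepsilon_h=\begin{cases}s+\min\{j,1\}&\text{if } h=2,\\1&\text{if } h=3,\\0&\text{if } h\ge4.\end{cases}$$
The first values are
$$\begin{array}{c|cccccc}
c&6,7,8&9&10,11,12&13&14&15,16,17\\\hline
\Phi_2(c)&-1&-1&1&1&3&6\\
\Phi_3(c)&0&1&4&5&8&14\\
\Phi_4(c)&1&2&6&7&11&21
\end{array}$$
\end{set}

\begin{thm}\label{bound}
Let $R$ be a one-dimensional Gorenstein local ring.
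\begin{enumerate}
\item If $e\le v+5$, then $H_R$ is non-decreasing.
\item If $e\ge v+6$, then $H_R(h-1)-H_R(h)\le\Phi_h(e-v)$ for all $h\ge2$.
\end{enumerate}
\end{thm}
\pf {\it 1.} If $c=0$, then $b_h=0$ for all $h\ge2$. If $1\le c\le5$, case $(b)$ of (\ref{key}) is impossible, since it requires $c\ge6$.

{\it 2.} The bounds in $(b)$ are non-decreasing in $r$, because $r^{[h]}$ is strictly increasing and $\kappa(r+1)\le\kappa(r)+1$. Their values at $r=1$ are $-1,0,1$, so they also hold in case $(a)$.

If $r=\binom a2+i$ with $1\le i\le a$, then $\kappa(r)=a$ and $r+2\kappa(r)+3=\binom{a+2}2+i+2$. Hence the largest $r$ allowed in $(b)$ is $\binom s2+j$. For this value $\kappa(r)=s-1+\min\{j,1\}$, and the bounds are the numbers $\Phi_h(c)$.\qd

\subsection{Symmetric semigroups attaining the bound.}

\begin{thm}\label{sharp}
For all $c\ge6$ and $n\ge2$ there are infinitely many symmetric numerical semigroups $S$ such that $R=k[[S]]$ has $e-v=c$ and
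$$H_R(h-1)-H_R(h)=\Phi_h(c)\qquad\text{for all }\ 2\le h\le n .$$
\end{thm}
\pf Let $s,q,j$ be as in (\ref{phi}). Put $N=4n$ and $U=\{0,1,N,\dots,N^{s-1}\}$. By uniqueness of the expansion in base $N$, we have $|hU\setminus(h-1)U|=\binom{s+h-1}h$ for $1\le h\le n+1$.

{\it Step 1.} Define an integer $K$ and a set $Z\subseteq\Z$ as follows; intervals are intervals of integers.
$$\begin{array}{lll}
q=0:&K=0,&Z=\N;\\
q=1:&K=n,&Z=[-n,-1]\cup[n,\infty);\\
q=2:&K=2n,&Z=[-2n,-n-1]\cup[0,n-1]\cup[2n,\infty);\\
q\ge3:&K=N^{q-1},&Z=\{-K\}\cup(\N\setminus\{K-1\}).
\end{array}$$
In each case $[K,\infty)\subseteq Z\subseteq[-K,\infty)$, and $z\in Z\iff-1-z\notin Z$. For $1\le i\le n$ let
$$\zeta_i=|(Z+iU)\setminus(Z+(i-1)U)|.$$
If $q\le2$, then $Z+iU=Z+[0,i]$, hence $\zeta_i=q$. If $q\ge3$, then
$$Z+iU=\N\cup\big(-K+i\{0,1,N,\dots,N^{q-2}\}\big),$$
hence $\zeta_1=q$ and $\zeta_i=\binom{q+i-2}i$ for $i\ge2$. In all cases
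\begin{equation}\label{zeta}
\zeta_1=q,\qquad\zeta_2-\zeta_1=\binom{j+1}2-\min\{j,1\},\qquad\zeta_h-\zeta_{h-1}=\binom{j+h-1}h\quad(3\le h\le n).
\end{equation}

{\it Step 2.} Choose any integer $\gamma>3K+(n+1)N^{s-1}$ and put
$$e=2\gamma,\quad P=\gamma+Z,\quad\Gamma=(e-1-U)\cup\{2e-1\},\quad Y=U\cup(P\setminus\Gamma),\quad S=\{0\}\cup(e+Y).$$
By the choice of $\gamma$, the set $(n+1)U$ lies below $P$, and both $P+P$ and $\Gamma$ are contained in $[\gamma+K,\infty)\subseteq P$. The set $Y\subseteq\N$ contains $0$ and all the integers $\ge e$ except $2e-1$. Moreover
$$a\in Y\iff e-1-a\notin Y\qquad(0\le a\le e-1).$$
Indeed $P$ has this property, and it is preserved when $e-1-U$ is exchanged for $U$. In particular $e-1\notin2Y$. It follows that $S$ is closed under addition, has multiplicity $e$, and is symmetric with Frobenius number $3e-1$.

{\it Step 3.} Since $P+P\subseteq P$, we have $hY\subseteq hU\cup(P+(h-1)U)$. Since $\Gamma+\N\subseteq P$, an element of the right-hand side which is not in $hY$ must belong to $\Gamma$.

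If $0\ne u\in U$, then $2u\notin Y$, so $e-1-u=u+(e-1-2u)\in2Y$. Also $2e-1=1+(2e-2)\in2Y$ and $e-1=1+(e-2)\in3Y$. Thus, of the $s+2$ elements of $\Gamma$, none lies in $Y$, all but one lie in $2Y$, and all lie in $3Y$. By (\ref{setting}.4),
$$b_h=\binom{s+h-1}h+\zeta_{h-1}+\eta_h\qquad(2\le h\le n+1),$$
where $\eta_2=s+1$, $\eta_3=1$, and $\eta_h=0$ for $h\ge4$. Hence $e-v=b_2=c$, and (\ref{zeta}) gives $b_{h+1}-b_h=\Phi_h(c)$ for $2\le h\le n$.\qd

\begin{coro}\label{levels}
Let $c\geq0$ and $h\ge2$. The following conditions are equivalent:
\begin{enumerate}
\item Some one-dimensional Gorenstein local ring with $e-v=c$ has $H_R$ decreasing at level $h$.
\item Some Gorenstein numerical semigroup ring with $e-v=c$ has $H_R$ decreasing at level $h$.
\item Either $h=2$ and $c\ge10$, or $h=3$ and $c\ge9$, or $h\ge4$ and $c\ge6$.
\end{enumerate}
\end{coro}
\pf The proof of (\ref{bound}) shows that $\Phi_h(c)$ is non-decreasing in $c$. By the table in (\ref{phi}), and since $\Phi_h(6)=1$ for $h\ge4$, condition {\it 3} says that $c\ge6$ and $\Phi_h(c)>0$. Now apply (\ref{bound}) and (\ref{sharp}).\qd

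\begin{ex}\label{small}\rm
The same idea gives small examples, which can be checked by hand.
\begin{enumerate}
\item Let $L=\{31,32,37\}$ and $S=\{0\}\cup L\cup\big([62,\infty)\setminus\{86,91,92,123\}\big)$. Then $S$ is symmetric with $f=123$. We have $2M=2L\cup([93,\infty)\setminus\{123\})$, and $hM=hL\cup[31h+31,\infty)$ for $h\ge3$. Hence $e=v+6$ and
$$H_R=[1,25,26,{\bf26,25},27,28,29,30,31\rightarrow].$$
\item Let $L=\{35,36,42,46\}$ and $S=\{0\}\cup L\cup\big([69,\infty)\setminus\{91,95,101,102,137\}\big)$. Then $S$ is symmetric with $f=137$. We have $2M=2L\cup([104,\infty)\setminus\{137\})$, and $hM=hL\cup[35h+34,\infty)$ for $h\ge3$. Hence $e=v+10$ and
$$H_R=[1,{\bf25,24},26,31,34,35\rightarrow].$$
\end{enumerate}
\end{ex}

\section{Decrease of the Hilbert function: complete intersections.}

To raise the embedding dimension we use quadratic extensions, in the spirit of \cite{OST}. If $a\in\m^2$ and $R'=R[T]/(T^2-a)$, the $h$-th power of the maximal ideal of $R'$ is $\m^h\oplus\m^{h-1}T$. Hence
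\begin{equation}\label{quad}
H_{R'}(h)=H_R(h)+H_R(h-1)\qquad(h\geq1).
\end{equation}
So $R'$ has embedding dimension $v+1$, and it is a complete intersection if $R$ is. If $R$ is a domain with normalization $k[[t]]$ and $a$ has odd order in $t$, then $R'$ is a domain of the same kind. If $R=k[[S]]$ and $a=t^b$ with $b\in2M$ odd, then $R'$ is the ring of the semigroup generated by $b$ and the doubles of the elements of $S$.

\subsection{Case $v\ge4$.}

Like the Cohen-Macaulay examples of \cite{GR,Or}, our construction starts from points in generic position. We turn them into a complete intersection by extracting roots of two coordinates.

\begin{thm}\label{ci}
Let $k$ be an infinite field and $v\ge4$. There is a one-dimensional complete intersection $R$ of embedding dimension $v$, with coefficient field $k$, whose Hilbert function is decreasing. If $k$ has characteristic zero, $R$ can be chosen to be a complete domain.
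\end{thm}
\pf Let $F\in k[W]$ be a monic polynomial of degree 28 such that any 28 of the monomials $1,W,\dots,W^{84}$ form a basis of $O_0=k[W]/(F)$. By Vandermonde's determinant we can take $F=\prod_{i=0}^{27}(W-\theta^i)$, where $\theta\in k^*$ has order greater than 84. In characteristic zero we can also take $F=(W-1)^{28}$. For $n\ge28$ put
$$f_1=x^{56}F(w/x^2),\qquad f_2=y^n-x^{n-4}(w^2-x^4),\qquad f_3=z^{n+1}-x^{n-27}(w^{14}-x^{28}),$$
and let $R=k[[x,y,z,w]]/(f_1,f_2,f_3)$. We shall prove that
\begin{equation}\label{slope}
H_R(h)=28n(n+1)-h-2\qquad\text{for }\ 6n+4\le h\le7n-2 .
\end{equation}

The $f_i$ are homogeneous for the weights $\deg x=\deg y=\deg z=1$, $\deg w=2$, and they are monic in $w,y,z$ respectively. So $\Lambda=k[x,y,z,w]/(f_1,f_2,f_3)$ is a graded free $k[x]$-module of rank $28n(n+1)$. The $f_i$ have no linear terms, hence $R$ is a one-dimensional complete intersection of embedding dimension 4. Setting $x=1$, $w=W$ embeds each component $\Lambda_i$ into
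$$O=O_0[y,z]/(y^n-a,\ z^{n+1}-b),\qquad\text{where } a=W^2-1,\ \ b=W^{14}-1 .$$
The ring $O$ is free over $O_0$, with basis $y^iz^j$, $0\le i<n$, $0\le j\le n$. Let $L_h\subseteq O$ be the $k$-span of the monomials in $y,z$ of degree at most $h$.

{\it Step 1.} Let $V_d\subseteq O_0$ be the span of the products $a^\alpha b^\beta$ with $\alpha+\beta\le d$. It is also the span of the corresponding monomials $W^{2\alpha+14\beta}$. For $d=6$ these are 28 distinct monomials, so the 28 products $a^\alpha b^\beta$ are linearly independent. A monomial in $y,z$ of degree less than $7n$ has the form
$$y^{i+\alpha n}z^{j+\beta(n+1)}=a^\alpha b^\beta y^iz^j,$$
with $y^iz^j$ in the above basis and $\alpha+\beta\le6$. Hence $\dim L_h=\binom{h+2}2$ for $h<7n$.

The space $V_4+WV_4$ is spanned by 30 distinct monomials of degree at most 57, so it equals $O_0$. Since $(2n-1)+4(n+1)=6n+3$, we get $L_{6n+3}+WL_{6n+3}=O$.

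{\it Step 2.} Let $\mathfrak M=(x,y,z,w)\Lambda$ and $h\ge6n+4$. The ideal $\mathfrak M^h$ is zero in degrees less than $h$, and its component of degree $h$ has image $L_h$ in $O$. For $i>h$, the image of its component of degree $i$ contains $L_{h-1}+WL_{h-1}=O$. The same description applies to $\mathfrak M^{h+1}$. So $\mathfrak M^h/\mathfrak M^{h+1}$ is $L_h$ in degree $h$, is $O/L_{h+1}$ in degree $h+1$, and is zero in all other degrees. By Step 1 this proves (\ref{slope}).

{\it Step 3.} Let $k$ have characteristic zero and $F=(W-1)^{28}$. Choose $N\ge7n$ such that $N-56$ is prime to $28n(n+1)$, and replace $f_1$ by $(w-x^2)^{28}-x^N$. This does not change $R/\m^{7n}$, so (\ref{slope}) still holds. The new ring is free over $k[[t^{28},t^N]]$, where $x=t^{28}$ and $w=x^2+t^N$. Hence it embeds into $k((t))[y,z]/(f_2,f_3)$.

The equations $f_2,f_3$ say that $y^n$ and $z^{n+1}$ are power series in $t$ of orders $28n+N-56$ and $28(n+1)+N-56$. These orders are prime to $n$ and to $n+1$ respectively, and $\gcd(n,n+1)=1$. So the last algebra is a totally ramified field extension of $k((t))$, of degree $n(n+1)$. Thus the new ring is a domain, and its normalization is a power series ring over $k$.

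Finally, by (\ref{slope}) $H_R$ decreases at $n-6$ consecutive levels. Take $n>v+2$ and apply (\ref{quad}) $v-4$ times; in the domain case, choose each time an element of odd order.\qd

By \cite{El} and \cite{Pu1}, the bound $v\geq4$ in (\ref{ci}) cannot be lowered.

\subsection{Case $v\ge6$: semigroup rings.}

The semigroups below are obtained by repeated gluing in the sense of \cite{De}. We make no attempt to keep their generators small.

\begin{thm}\label{cisemi}
For every $v\ge6$ there is a numerical semigroup $S$ of embedding dimension $v$ such that $k[[S]]$ is a complete intersection with decreasing Hilbert function.
\end{thm}
\pf Fix $\omega=18000$ and let $n$ be large. Put $n_1=4n+1$, $n_2=3n+1$, $d=n_1n_2$ and $e=30d$. Note that $\gcd(9n_1,n_2)=1$. Let $S$ be generated by
$$e,\quad g_1=(\omega+1)e+15d,\quad g_2=(\omega+1)e+10d,\quad g_3=(\omega+1)e+4d,\quad y=e+n_2,\quad z=e+9n_1 .$$

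{\it Step 1.} The generators have greatest common divisor 1, and
\begin{gather*}
2g_1=(2\omega+3)e,\qquad3g_2=(3\omega+4)e,\qquad5g_3=2g_2+3(\omega+1)e,\\
n_1y=g_1+4g_3+(n_1-5\omega-6)e,\qquad n_2z=g_1+2g_2+g_3+(n_2-4\omega-5)e .
\end{gather*}
The five corresponding binomials define a quotient of a power series ring in six variables. This quotient is free over $k[[t^e]]$, of rank $2\cdot3\cdot5\cdot n_1n_2=e$. It maps onto $R=k[[S]]$, which is free of the same rank, so it is isomorphic to $R$. The binomials have no linear terms. Thus $R$ is a complete intersection of embedding dimension 6.

Let $Q_h\subseteq\Z/e\Z$ be the set of the classes of $in_2+9jn_1$, with $i,j\ge0$ and $i+j\le h$.

{\it Step 2: $|Q_h|=\binom{h+2}2$ for $h\le21n$.} Suppose that two pairs give the same class, and let $(i,j)$ be their difference. Then $|i|,|j|,|i+j|\le21n$, and $e$ divides $in_2+9jn_1$. Hence $(i,j)=(\alpha n_1,\beta n_2)$, with $\alpha+9\beta\equiv0\pmod{30}$, $|\alpha|\le5$ and $|\beta|\le6$. The only non-zero solutions are $(\alpha,\beta)=\pm(3,3)$. They give $|i+j|=21n+6$, which is impossible.

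{\it Step 3: $Q_{20n+4}+\{0,4d,10d,15d\}=\Z/e\Z$.} The classes modulo 30 of the numbers $\alpha+9\beta$, with $\alpha,\beta\ge0$ and $4\alpha+3\beta\le13$, form the set
$$T=\{0,1,2,3,6,9,10,11,18,19,27,28\}.$$
Now $T+4$ contains $4,5,7,13,14,15,22,23$; \ $T+10$ contains $8,12,16,20,21,29$; \ and $T+15$ contains $17,24,25,26$. So $T+\{0,4,10,15\}=\Z/30\Z$.

Every integer is congruent modulo $d$ to some $in_2+9jn_1$ with $0\le i<n_1$ and $0\le j<n_2$. Hence modulo $e$ it is congruent to
$$(i+\alpha n_1)n_2+9(j+\beta n_2)n_1+wd,$$
with $\alpha,\beta$ as above and $w\in\{0,4,10,15\}$. Finally $i+\alpha n_1+j+\beta n_2\le(4\alpha+3\beta+7)n+\alpha+\beta\le20n+4$.

{\it Step 4.} Let $g(h)=|\N\setminus(hM-he)|$. The set $hM-he$ is stable under addition of $e$. So $g(h)=\sum_\rho\lfloor a_\rho/e\rfloor$, where $a_\rho$ is its least element in the class $\rho\in\Z/e\Z$.

If $\rho\notin Q_{h+\omega}$, write an element of $hM$ in the class $\rho$ as a sum of at least $h$ generators. The sum involves either some $g_i$, or more than $h+\omega$ summands equal to $y$ or $z$. In both cases it is at least $(h+\omega)e$. Hence $a_\rho\ge\omega e$, and
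$$g(h)\ge\omega\Big(e-\binom{h+\omega+2}2\Big).$$
Let now $20n+5\le h\le21n$. If $\rho\in Q_h$, then $a_\rho\le9n_1h<63d<3e$. For any $\rho$, Step 3 gives $a_\rho<\omega e+15d+63d<(\omega+3)e$. By Step 2,
$$g(h)\le2e+\omega\Big(e-\binom{h+2}2\Big).$$

{\it Step 5.} By (\ref{setting}), $g(h)-g(h+1)=b_{h+1}=e-H_R(h)$. Put $m=\lfloor n/3\rfloor$ and $h_0=\lfloor41n/2\rfloor$. For $h_0-(v-6)\le h\le h_0$ and $n$ large, both $h-m$ and $h+m$ lie in $[20n+5,21n]$. So Step 4 gives
\begin{align*}
\sum_{i=0}^{m-1}\big(H_R(h+i)-H_R(h-m+i)\big)&=g(h+m)+g(h-m)-2g(h)\\
&\le4e+\omega^2(2h+\omega+3)-\omega m^2=-560n^2+O(n).
\end{align*}
For $n$ large all these sums are negative, so $H_R$ is decreasing. Now apply (\ref{quad}) $v-6$ times, each time with a monomial of odd exponent. We obtain a complete intersection semigroup ring of embedding dimension $v$. Its sum at $h=h_0$ is a combination, with positive coefficients, of the negative sums above. Hence its Hilbert function is decreasing too.\qd

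\begin{thebibliography}{OST}\small
\bibitem[BN]{BN} C. Blancafort, S. Nollet, {\it Hilbert polynomials over Artinian rings}, Illinois J. Math. 43 (1999).
\bibitem[BH]{BH} W. Bruns, J. Herzog, {\it Cohen-Macaulay rings}, revised edition, Cambridge University Press, 1998.
\bibitem[DDM]{DDM} M. D'Anna, M. Di Marca, V. Micale, {\it On the Hilbert function of the tangent cone of a monomial curve}, arXiv:1506.01797.
\bibitem[De]{De} C. Delorme, {\it Sous-mono\"\i des d'intersection compl\`ete de $\N$}, Ann. Sci. \'Ecole Norm. Sup. 9 (1976), 145--154.
\bibitem[El]{El} J. Elias, {\it The conjecture of Sally on the Hilbert function for curve singularities}, J. Algebra 160 (1993), 42--49.
\bibitem[ERV]{ERV} J. Elias, M. E. Rossi, G. Valla, {\it On the Hilbert function of one-dimensional local complete intersections}, arXiv:1205.5357.
\bibitem[GR]{GR} S. K. Gupta, L. G. Roberts, {\it Cartesian squares and ordinary singularities of curves}, Comm. Algebra 11 (1983), 127--182.
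\bibitem[Ka]{Ka} G. O. H. Katona, {\it A theorem of finite sets}, in: Theory of Graphs (Tihany, 1966), Academic Press, 1968, 187--207.
\bibitem[Kr]{Kr} J. B. Kruskal, {\it The number of simplices in a complex}, in: Mathematical Optimization Techniques, University of California Press, 1963, 251--278.
\bibitem[Ku]{Ku} E. Kunz, {\it The value-semigroup of a one-dimensional Gorenstein ring}, Proc. Amer. Math. Soc. 25 (1970), 748--751.
\bibitem[MT]{MT} S. Molinelli, G. Tamone, {\it On the Hilbert function of certain rings of monomial curves}, J. Pure Appl. Algebra 101 (1995), 191--206.
\bibitem[OST]{OST} A. Oneto, F. Strazzanti, G. Tamone, {\it One-dimensional Gorenstein local rings with decreasing Hilbert function}, arXiv:1602.00334.
\bibitem[OT]{OT} A. Oneto, G. Tamone, {\it On semigroup rings with decreasing Hilbert function}, arXiv:1602.00327.
\bibitem[Or]{Or} F. Orecchia, {\it One-dimensional local rings with reduced associated graded ring and their Hilbert functions}, Manuscripta Math. 32 (1980), 391--405.
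\bibitem[Pu1]{Pu1} T. J. Puthenpurakal, {\it The Hilbert function of a maximal Cohen-Macaulay module, Part II}, arXiv:1109.5326.
\bibitem[Pu2]{Pu2} T. J. Puthenpurakal, {\it On the monotonicity of Hilbert functions}, arXiv:1501.07395.
\bibitem[Ro]{Ro} M. E. Rossi, {\it Hilbert functions of Cohen-Macaulay local rings}, in: Commutative Algebra and its Connections to Geometry, Contemp. Math. 555, Amer. Math. Soc., 2011.
\bibitem[Wa]{Wa} J. Watanabe, {\it $\m$-full ideals}, Nagoya Math. J. 106 (1987), 101--111.
\end{thebibliography}

\end{document}
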